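# Littlewood's one-sphere problem in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a relatively compact smooth domain in a Riemannian manifold of dimension $n\ge3$. We prove that a bounded continuous function on $D$ is harmonic if, at each point, it equals its mean over one sphere about that point. Nothing is assumed about boundary behaviour or about how the radius depends on the point. This removes the boundary hypothesis from a theorem of Biswas and Dewan, and solves Littlewood's one-sphere problem for the ball in $\mathbb R^n$, $n\geq 3$. We also prove the corresponding Liouville theorem in $\mathbb R^n$. In dimension two, where the statement is false, we show that harmonicity is equivalent to the existence of nontangential limits almost everywhere.

## 1. Introduction

Let $D$ be a domain in a smooth Riemannian manifold of dimension $n$. Write $B(x,r)$ for a geodesic ball and $\omega_{x,r}$ for its harmonic measure seen from the centre. In $\mathbb R^n$ this is normalized surface measure. Following [BD], a continuous function $f$ on $D$ has the *restricted mean value property* (RMVP) if for each $x\in D$ there is one radius $r$ with $0<r<\operatorname{inj}(x)$, $\overline{B(x,r)}\subset D$ and
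$$f(x)=\int f\,d\omega_{x,r}.\tag{1}$$

### Previous results

Kellogg [Ke] proved that the RMVP implies harmonicity for functions continuous on the closure of a bounded Euclidean domain. Littlewood [Li] asked whether boundedness suffices in the disc. Hansen and Nadirashvili showed that it does not [HN2, H3], although the analogous statement for means over solid balls holds in every dimension [HN1]. In the whole plane, Hansen [H1, H2] proved that a bounded continuous function satisfying (1) with $r\le|x|+M$ is constant.

For $n\ge3$, the problems for the unit ball and for the whole space are both recorded as unsolved in [HNi]. The first is listed as open again in [BD] and [De]. Positive results were known under additional hypotheses:

* Heath [He] assumes that the radius is a Lipschitz function of $x$ with constant less than $1$.
* Biswas and Dewan [BD, Theorem 1.2], extending Fenton [Fe], treat relatively compact smooth Riemannian domains. They assume that the bounded function $f$ has unrestricted limits at almost every boundary point.
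* Dewan [De] needs limits only within the cones $\{d(x,\xi)\le(1+\alpha)d(x,\partial D)\}$ for one $\alpha>0$. In exchange he requires $r\le\kappa\, d(x,\partial D)$ with $\kappa<\alpha/(4+\alpha)$.

### New results

In Theorems A and C, $D$ is a relatively compact domain with nonempty smooth boundary.

**Theorem A.** *If $n\ge3$, every bounded continuous function on $D$ with the RMVP is harmonic. In particular, this holds for the unit ball of $\mathbb R^n$.*

**Theorem B.** *Let $n\ge3$ and $M>0$. Let $f$ be bounded and continuous on $\mathbb R^n$. If for every $x$ the identity (1) holds for some $r\in(0,|x|+M]$, then $f$ is constant.*

By [HN2], the restriction $n\ge3$ in Theorem A is sharp. In the remaining dimension we prove the following.

**Theorem C.** *If $n=2$, a bounded continuous function on $D$ with the RMVP is harmonic if and only if it has nontangential limits at almost every point of $\partial D$.*

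Here nontangential limits refer to cones of all apertures, and the radii are unrestricted. Theorems A and C therefore strengthen [BD, Theorem 1.2] in every dimension $n\geq 2$.

### Method

If $f$ is not harmonic, we obtain nonnegative functions $\varphi_1,\varphi_2$ with the RMVP whose sum is harmonic and of size one, and which are tiny at two nearby points (Section 7). We show that this is impossible.

Iterating the mean value identity from a point where $\varphi_2$ is small produces a measure $\nu$ with an $L^2$ density. The spheres making up $\nu$ cross every sphere that surrounds part of $\nu$ (Lemma 4). Hence the centres of such surrounding spheres on which $\varphi_1$ is small form a set too thin to block diffusion. The key estimate for this is Lemma 3(c), which is critical when $n=3$. The sublevel sets of $\varphi_1$ must then keep growing, and they run out of room (Section 6).

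Several ideas are borrowed. Lemma 1 is a version of the transfinite sweeping of [HN1]. The use of $L^2$ bounds for unions of spheres follows Mitsis [Mi]. Lemma 5 uses Moser's logarithmic estimate, and the final iteration follows Krylov and Safonov (see [GT] for both). For standard facts on reduced functions and balayage, see [CC].

We write $\mu(\Psi)=\int\Psi\,d\mu$, and $C_b(U)$ for the bounded continuous functions on $U$.

## 2. Flows

Let $U$ be an open subset of a relatively compact smooth domain with Green function $G$. Let $O$ be a Borel set with compact closure in $U$. Suppose that each $x\in O$ has a ball $B_x=B(x,r(x))$, where $r$ is Borel, $0<r(x)<\operatorname{inj}(x)$ and $\overline{B_x}\subset U$. Put $\omega_x=\omega_{x,r(x)}$ and $P\Psi(x)=\omega_x(\Psi)$.

Let $G_x$ be the Green function of $B_x$ with pole $x$, extended by zero. For a bounded continuous potential $\Psi=G\lambda$,
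$$\Psi(x)-P\Psi(x)=\int G_x\,d\lambda.\tag{2}$$

**Lemma 1.** *For each finite measure $\alpha$ on $U$ there are a $\sigma$-finite measure $m$ on $O$ and a finite measure $\beta$ on $U\setminus O$ such that*
$$\beta(\Psi)-\alpha(\Psi)=\int(P\Psi-\Psi)\,dm\tag{3}$$
*whenever $\Psi\in C_b(U)$ and $(P\Psi-\Psi)_+\in L^1(m)$. Moreover, $u:=\int G_x\,dm(x)\le G\alpha$ everywhere.*

We call $(m,\beta)$ a *flow from $\alpha$ in $O$*. By (3), $\beta(U)=\alpha(U)$. Also $\beta(\varphi)\le\alpha(\varphi)$ whenever $\varphi\in C_b(U)$ and $P\varphi\le\varphi$ on $O$.

*Proof.* Call $(m,\beta)$ a partial flow if it satisfies (3), with $\beta$ allowed to charge $O$. The pair $(0,\alpha)$ is one. Say that $(m',\beta')$ extends $(m,\beta)$ if $m'\ge m$ and $\beta'|_{U\setminus O}\ge\beta|_{U\setminus O}$. With $q=G1$ we have $q-Pq>0$, and
$$T(m):=\int(q-Pq)\,dm\le\alpha(q).$$
In particular $m$ is $\sigma$-finite.

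Choose successive extensions $(m_k,\beta_k)$ such that $T(m_{k+1})$ is within $2^{-k}$ of the supremum of $T$ over all extensions of $(m_k,\beta_k)$. Let $m=\sup m_k$. The measures $\beta_k|_{U\setminus O}$ increase, and a subsequence of $\beta_k|_O$ converges weakly on the compact set $\overline O$. Let $\beta$ be the sum of the two limits.

By monotone convergence, $(m,\beta)$ is a partial flow. It extends every $(m_k,\beta_k)$, so none of its extensions has larger $T$. But
$$\Big(m+\beta|_O,\ \ \beta|_{U\setminus O}+\int_O\omega_x\,d\beta(x)\Big)$$
is an extension. Hence $\beta(O)=0$.

Applying (2) and (3) to potentials of nonnegative test functions gives $u\le G\alpha$ almost everywhere. The inequality then holds everywhere, because $u$ is lower semicontinuous and a superharmonic function equals its essential lower limit. ∎

Borel radii will be obtained as follows. A $\sigma$-compact set of pairs $(x,r)$ contains the graph of a Borel function on its projection: for each $x$, take the largest $r$ in the first compact piece that has a point over $x$.

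## 3. Nearly flat metrics

Call a smooth metric on $\mathbb R^n$ *nearly flat* if it is within $\epsilon_n$ of the Euclidean metric in $C^{20}(\mathbb R^n)$, where $\epsilon_n$ is a sufficiently small dimensional constant. This class is preserved by translations and magnifications. All radii and distances below are at most $10^4$.

We write $d$ for Riemannian distance, $Q(x,r)$ for a Euclidean ball, and $|\cdot|$ for Lebesgue measure. Densities and $L^p$ norms refer to Riemannian volume, which is comparable to Lebesgue measure. In Sections 3–6 the metric is nearly flat, and constants depend only on $n$ unless stated otherwise.

Let $\sigma_{x,r}$ be the image of normalized measure on the unit sphere of $T_x$ under $\xi\mapsto\exp_x(r\xi)$. Put $\sigma_x=\sigma_{x,r(x)}$. Let $X$ be either $\mathbb R^n$ or a half-space $\{x_n>\text{const}\}$. The *height* $\operatorname{ht}(x)$ is the Euclidean distance from $x$ to $\mathbb R^n\setminus X$. It is $+\infty$ if $X=\mathbb R^n$.

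The next three facts are standard. They follow from smooth dependence of geodesics on the metric, and from the Schauder estimates and Hopf's lemma after rescaling a ball to unit size.

* **(F1)** $0.99|x-y|\le d(x,y)\le1.01|x-y|$. The coordinate Hessian of $d(x,\cdot)^2$ is at least the identity, and $\Delta\, d(x,\cdot)^2\ge n$.
* **(F2)** $\omega_{x,r}\asymp\sigma_{x,r}$. The Green function $G_x$ of $B(x,r)$ satisfies $\int G_x\asymp r^2$. If $r/2\le d(x,z)<r$, then $G_x(z)\lesssim r^{1-n}(r-d(x,z))$. If $d(x,z)\le r/2$, then $G_x(z)\gtrsim d(x,z)^{2-n}$.
* **(F3)** $\sigma_{x,r}(Q(z,s))\lesssim\min(1,s/r)^{n-1}$. The two sides are comparable if $z\in\partial B(x,r)$.

We need two consequences, for balls $B=B(x,r)\subset X$.

* **(F4)** The set $\overline B\cap\{\operatorname{ht}\le h\}$ has diameter $\lesssim\sqrt{hr}$.
* **(F5)** There is $b\in(0,1/100)$ with the following property. If $r\le100$, $B$ contains a point of height at least $1/10$, and $z\in\partial B$, then $\sigma_{x,r}\big(Q(z,1/10)\cap\{\operatorname{ht}\ge b\}\big)\ge b$.

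For (F4), take two points of the set at distance $\ell$. Their midpoint has height at most $h$. By (F1) it lies in $B$ at distance $\gtrsim\ell^2/r$ from $\partial B$, so $\ell^2/r\lesssim h$. For (F5), the whole sphere lies in the stated set if $r\le1/50$. For larger $r$, use (F3) and (F4). We fix $b$ from now on.

**In the rest of Sections 3–6, $n\ge3$.** For spheres $\partial B(x,r)$ and $\partial B(y,s)$ with $x\ne y$, put
$$\ell=d(x,y),\qquad t=\frac{\ell^2+s^2-r^2}{2\ell s}.$$
Then $|t|<1$ exactly when $|r-\ell|<s<r+\ell$.

In polar coordinates about $x$, volume is $j(x,z)r^{n-1}\,d\sigma_{x,r}(z)\,dr$, where $j$ is smooth and close to a positive constant. So, for bounded Borel $\chi\geq0$, the measure $\int\chi(r)\sigma_{x,r}\,dr$ has density
$$z\mapsto \chi(d(x,z))\,j(x,z)^{-1}d(x,z)^{1-n}.\tag{4}$$

**Lemma 2.** *The integral of (4) against $\sigma_{y,s}$ equals $\int\chi(r)K(x,r;y,s)\,dr$, where*
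$$K(x,r;y,s)=\frac{r^{2-n}}{\ell s}\,k_{x,y}(s,t)\,(1-t^2)^{(n-3)/2}\,\mathbf 1_{|t|<1}.\tag{5}$$
*Here $k_{x,y}\asymp1$, and $k_{x,y}$ is Hölder continuous in $(s,t)$, uniformly in $x$, $y$ and the metric. The kernel $K$ is symmetric in the two spheres. Also,*
$$\sigma_{y,s}(B(x,r))\lesssim(1-t)_+^{(n-1)/2},\qquad \sigma_{y,s}(B(x,r)^c)\lesssim(1+t)_+^{(n-1)/2}.\tag{6}$$

*Proof.* Write $x=\exp_y(\ell e)$. For a unit vector $\xi\in T_y$, set
$$\psi(s,\xi)=\frac{\ell^2+s^2-d(x,\exp_y s\xi)^2}{2\ell s}.$$
In the flat case $\psi=e\cdot\xi$. In general, the function $\frac12(|v|^2+|w|^2-d(\exp_yv,\exp_yw)^2)$ is $C^{10}$-close to $v\cdot w$, and it vanishes when $v=0$ or $w=0$. By Taylor's formula, $\psi$ is $C^8$-close to $e\cdot\xi$ as a function of $(s,\xi)$, uniformly in $\ell$. Also $\psi(s,\pm e)=\pm1$, and $|\psi|\le1$ by the triangle inequality.

Write $\xi=e\cos\vartheta+\xi'\sin\vartheta$ with $\xi'\perp e$. The functions $1-\psi$ and $1+\psi$ vanish to second order at $\vartheta=0$ and $\vartheta=\pi$, respectively. So both ratios $(1\mp\psi)/(1\mp\cos\vartheta)$ are $C^4$-close to $1$. Consequently, for fixed $\xi'$, the map $\vartheta\mapsto\arccos\psi$ is a diffeomorphism of $[0,\pi]$ that is $C^3$-close to the identity, jointly in $(s,\vartheta)$.

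Change variables in $\sin^{n-2}\vartheta\,d\vartheta\,d\xi'$. The image of $j(x,\cdot)^{-1}\sigma_{y,s}$ under $\psi$ then has density $k_{x,y}(s,t)(1-t^2)^{(n-3)/2}$, where $k_{x,y}\asymp1$ is uniformly Lipschitz in $(s,\arccos t)$. Since $|dt|=r\,dr/(\ell s)$, this gives (5). It also gives (6), because $\exp_ys\xi\in B(x,r)$ exactly when $\psi>t$.

Finally, compute the inner product of two densities of the form (4) in both orders. This shows that $K$ is symmetric for almost every $(r,s)$, and hence everywhere, by continuity on $\{|t|<1\}$. ∎

Because $n\ge3$, we have $K\lesssim K^*:=r^{2-n}(\ell s)^{-1}\mathbf 1_{|t|<1}$. For $s\le2r$,
$$K^*(x,r;y,s)\lesssim r^{-2}\ell^{2-n}\mathbf 1_{\ell\le3r}+s^{-n}\sigma_{x,r}(B(y,2s)).\tag{7}$$
Indeed, suppose $|t|<1$. If $s\ge r/4$, then $\ell\le3r$ and $K^*\lesssim r^{1-n}/\ell\lesssim r^{-2}\ell^{2-n}$. If $s<r/4$, then $K^*\lesssim r^{1-n}/s$, and $\partial B(x,r)$ passes within distance $s$ of $y$, so (F3) applies.

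## 4. Superpositions of spheres

A measure $\mu$ on pairs $(x,r)$ with $0<r\le100$ is *$A$-admissible* if its mass is at most $A$ and, for $\mu$-almost every $(x,r)$,
$$\int_{\ell\le\rho,\ s\le\rho}\ell^{2-n}\,d\mu(y,s)\le A\rho^2\qquad\text{for all }\rho>0.\tag{8}$$
Such a measure gives no mass to a single centre. The bound $100$ serves only to keep us within the range of Section 3. Put $S\mu=\int\sigma_{x,r}\,d\mu$.

**Lemma 3.** *Let $\mu$ and $\mu'$ be $A$-admissible.*

*(a) $S\mu$ has a density, and $\|S\mu\|_2\le C(A)$.*

*(b) $\langle S\mu,S\mu'\rangle\ge\iint K\,d\mu\,d\mu'$.*

*(c) For $0<\theta<1/10$ we can write $S\mu=g^\flat+g^\sharp$ with*
$$\|g^\flat\|_3\le C(A,\theta),\qquad \|g^\sharp\|_2^2\le\theta+C\iint_{\ell\le2\theta r}r^{-2}\ell^{2-n}\,d\mu(y,s)\,d\mu(x,r).$$
*The last constant $C$ depends only on $n$.*

*Proof.* Let $\Gamma=\int r^{-n}\mathbf 1_{B(x,4r)}\,d\mu$. We first check that
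$$\|\Gamma\|_2+\|\Gamma\|_3\le C(A).$$
Expand $\int\Gamma^3$ and order the radii as $r_1\ge r_2\ge r_3$. The three balls meet in volume $\lesssim r_3^n$, and they meet only if $d(x_1,x_2)\le8r_1$ and $d(x_2,x_3)\le8r_2$. By (8), $\mu\{(y,s):s\le r,\ \ell\le8r\}\lesssim Ar^n$. Integrating over the third ball and then the second gives the bound. The square is treated in the same way.

(a) Let $\pi$ be a bounded probability density on $[1,2]$. Let $\mu_\pi$ be the image of $\mu\otimes\pi$ under $(x,r,\lambda)\mapsto(x,\lambda r)$. By (4),
$$S\mu_\pi\lesssim\|\pi\|_\infty\Gamma.\tag{9}$$
By Lemma 2, $\|S\mu_\pi\|_2^2=\iint K\,d\mu_\pi d\mu_\pi$. By symmetry we may restrict to pairs whose undilated radii satisfy $s\le r$, at the cost of a factor $2$. Then (7) and (8) give
$$\|S\mu_\pi\|_2^2\lesssim A^2+\langle S\mu_\pi,\Gamma\rangle.$$
The left side is finite by (9). Hence $\|S\mu_\pi\|_2\le C(A)$, independently of $\pi$. As $\pi$ concentrates at $1$, $S\mu_\pi\to S\mu$ weakly as measures, and therefore weakly in $L^2$.

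(b) Lemma 2 gives $\langle S\mu_\pi,S\mu'\rangle=\iint K\,d\mu_\pi d\mu'$. Let $\pi$ concentrate at $1$ and apply Fatou's lemma, noting that $K$ is lower semicontinuous in $r$.

(c) By weak compactness in $L^2$ and $L^3$, it suffices to decompose $S\mu_\pi$ with bounds independent of $\pi$. The measure $\mu_\pi$ also satisfies (8). We therefore rename $\mu_\pi$ as $\mu$, and prove the estimate with $\theta r$ in place of $2\theta r$.

For $\lambda=1+\varepsilon$ with $0\le\varepsilon\le\theta/2$, let $g_\lambda=\int\sigma_{x,\lambda r}\,d\mu$. By (a), $\|g_\lambda\|_2\le C(A)$. We omit $x,y$ from the notation for $K$. Because the radii have been smoothed, Lemma 2 gives
$$\|g_1-g_\lambda\|_2^2=\iint\mathcal D\,d\mu\,d\mu\le2\iint_{s\le r}\mathcal D_+\,d\mu\,d\mu,$$
where
$$\mathcal D=[K(r,s)-K(r,\lambda s)]+[K(\lambda r,\lambda s)-K(\lambda r,s)].$$
Assume $s\le r$ from now on.

*Pairs with $\ell\le\theta r$.* The terms $K(r,s)$ and $K(\lambda r,\lambda s)$ vanish unless $s>r/2$. Hence $\mathcal D_+\lesssim r^{-2}\ell^{2-n}$.

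*Pairs with $\ell>\theta r$.* Let $\rho\in\{r,\lambda r\}$. Then $\lambda s<\rho+\ell$.

Suppose first that $|\rho-\ell|<s$. As $s'$ runs through $[s,\lambda s]$, the parameter $t$ of the pair of radii $(\rho,s')$ stays in $(-1,1)$, and
$$|s'\partial_{s'}t|=|s'/\ell-t|\le 2/\theta+1.$$
The factor $k_{x,y}(s,t)(1-t^2)^{(n-3)/2}$ is uniformly continuous on $\{|t|<1\}$. Thus
$$|K(\rho,\lambda s)-K(\rho,s)|\le o(1)K^*(\rho,s),$$
where $o(1)\to0$ as $\varepsilon\to0$, at a rate depending only on $n$ and $\theta$.

If instead $|\rho-\ell|\ge s$, then $K(\rho,s)=0$. For $\rho=r$, this makes the first bracket of $\mathcal D$ nonpositive. For $\rho=\lambda r$, the second bracket then vanishes unless
$$s\le|\lambda r-\ell|<\lambda s.\tag{10}$$
Altogether,
$$\mathcal D_+\le o(1)\big[K^*(r,s)+K^*(\lambda r,s)\big]+C\frac{r^{2-n}}{\ell s}\mathbf 1_{(10)}.\tag{11}$$
By (7) and (8), the integral of the bracket in (11) over $\{s\le r\}$ is $\lesssim A^2+\langle g_1+g_\lambda,\Gamma\rangle\le C(A)$.

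It remains to show that, for a fixed pair of spheres, (10) holds for few $\varepsilon$. There are two cases.

* Suppose $s\le\lambda r-\ell<\lambda s$. Then $\varepsilon(r-s)<\ell+s-r\le\varepsilon r$, and $r-s\ge\ell-\varepsilon r\ge\theta r/2$. These $\varepsilon$ have $d\varepsilon/\varepsilon$-measure at most $\log\frac r{r-s}\le\frac{2s}{\theta r}$.
* Suppose $s\le\ell-\lambda r<\lambda s$. Then $\varepsilon r\le\ell-r-s<\varepsilon(r+s)$. These $\varepsilon$ have $d\varepsilon/\varepsilon$-measure at most $\log(1+s/r)\le s/r$.

Now average over $\varepsilon\in[\varepsilon_0^2,\varepsilon_0]$ with the probability measure $d\varepsilon/(\varepsilon\log(1/\varepsilon_0))$. Condition (10) forces $\ell\le3r$, so the average of the last term in (11) is at most
$$\frac{C}{\theta\log(1/\varepsilon_0)}\,r^{-2}\ell^{2-n}\mathbf 1_{\ell\le3r}.$$
By (8), its integral over $\{s\le r\}$ is at most $CA^2/(\theta\log(1/\varepsilon_0))$. Hence, for small $\varepsilon_0=\varepsilon_0(A,\theta)$, the pairs with $\ell>\theta r$ contribute at most $\theta$ to the average of $\|g_1-g_\lambda\|_2^2$.

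Let $g^\flat$ be the average of $g_\lambda$, and let $g^\sharp=g_1-g^\flat$. The bound for $g^\flat$ follows from (9). The bound for $g^\sharp$ follows from Jensen's inequality. ∎

A *source* is a compactly supported measure $\alpha$ with $\alpha(Q(z,s))\le s^{n-1}$ for all $z$ and $s$. We identify measures on centres with measures on pairs through $x\mapsto(x,r(x))$.

**Lemma 4.** *Let $(m,\beta)$ be a flow from a source $\alpha$, with $U\subset Q(0,200)$ and $r\le100$ on $O$. Then $\mu'=r^2m$ is $C$-admissible. If $\nu=S\mu'$, then every ball $B=B(x,r)$ with $r\le100$ and $\alpha(B)=0$ satisfies*
$$\nu(B)\lesssim r^n\int K(x,r;y,s)\,d\mu'(y,s).\tag{12}$$

*Proof.* Take $G$ to be the Green function of $Q(0,300)$. Then $u\le G\alpha\le C$, so $\int r^2dm\lesssim\int u\le C$.

Fix $x$, and let $y\in O$ satisfy $\ell\le\rho$ and $s=r(y)\le\rho$. Using (F2) separately for $\ell\le s/2$ and for $\ell>s/2$, we get
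$$s^2\ell^{2-n}\lesssim\rho^2G_y(x)+\int_{B(x,2\rho)}G_y(z)\,d(x,z)^{2-n}\,dz.$$
Integrating against $m$ and using $u\le C$ proves (8).

To prove (12), let $\Psi_0=r^2-d(x,\cdot)^2$ and $\Psi=(\Psi_0)_+$. We claim that, for $y\ne x$,
$$\omega_{y,s}(\Psi)-\Psi(y)+c\,s^2\sigma_{y,s}(B)\le C\,r^ns^2K(x,r;y,s).\tag{13}$$
The right side is comparable to $(r^2s/\ell)(1-t^2)^{(n-3)/2}\mathbf 1_{|t|<1}$.

If $t\ge1$, the sphere $\partial B(y,s)$ misses $B$, and (13) is trivial.

Suppose $0\le t<1$. On that sphere, $\Psi-\Psi(y)\le2r\min(r,s)\mathbf 1_B$. By (6), the left side of (13) is at most
$$C\big(r\min(r,s)+s^2\big)(1-t)^{(n-1)/2}.$$
Since $\ell<r+s$, we have $r\min(r,s)\le2r^2s/\ell$. Also $1-t\le r^2/(2\ell s)$. These two bounds give (13).

Suppose $t<0$, so that $\ell^2+s^2<r^2$. Then $\Psi(y)=\Psi_0(y)$. By (F1) and (F2), $\omega_{y,s}(\Psi_0)-\Psi_0(y)\le-cs^2$. On the sphere, $\Psi-\Psi_0\le2\ell s\,\mathbf 1_{B^c}$, and $\ell s\le r^2s/\ell$. Now (13) follows from (6).

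We may assume that the right side of (12) is finite. Integrate (13) against $m$. By (3), the first two terms integrate to $\beta(\Psi)-\alpha(\Psi)=\beta(\Psi)\ge0$. This proves (12). ∎

## 5. Propagation past soft obstacles

A Borel set $F$ is *$(\Lambda,\tau)$-soft* if each compact $F'\subset F$ admits $w\in C_c^\infty(\mathbb R^n)$ with $w\ge1$ on $F'$ and, in the Euclidean metric,
$$\int\big(|\nabla w|^2+\tau^{-2}w^2\big)\,dx\le\Lambda.\tag{14}$$
Decreasing $\tau$ strengthens this condition.

If $F$ is not soft, some compact subset has capacity at least $\Lambda$ for $-\Delta+\tau^{-2}$. Its equilibrium measure has mass at least $\Lambda$, and potential at most $1$ on its support [AH, Chapter 2]. The fundamental solution of this operator is $\gtrsim|x|^{2-n}$ for $|x|\le\tau$. So there is a probability measure $\mu$ with compact support in $F$ such that
$$\int_{|x-y|\le\tau}|x-y|^{2-n}\,d\mu(y)\le C/\Lambda\qquad(x\in\operatorname{supp}\mu).\tag{15}$$

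We also use the trace inequality [MZ]: for every source $\alpha$,
$$\int|g|\,d\alpha\le C\int|\nabla g|\qquad(g\in C_c^1(\mathbb R^n)).\tag{16}$$

For an open set $\Omega$, let $\Omega_a$ be the set of its points at Euclidean distance at least $a$ from $\partial\Omega$. From now on, $t$ denotes a positive level.

**Lemma 5.** *There is $a_0=a_0(n)\in(0,b/2)$ such that, for all $a\in(0,1)$ and $\Lambda\ge1$, there are $\tau,c>0$ and $L>1$ with the following property. Assume:*

* *$U$ is open, and $\Omega\subset Q(0,50)$ is convex and open with $\overline\Omega\subset U$.*
* *Balls $B_x$ with Borel radii and $\overline{B_x}\subset U$ are given for $x\in\Omega$. A function $0\le\varphi\in C_b(U)$ satisfies $P\varphi\le\varphi$ on $\Omega$.*
* *$F$ is $(\Lambda,\tau)$-soft, and $\alpha$ is a source of mass at least $a$ carried by $\Omega_a\cap\{\varphi\le t\}$. If $F=\emptyset$, then $\alpha$ may instead be a unit point mass in that set.*
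* *$Q'\subset\Omega_a$ is a Euclidean ball of radius $1/10$, and $V\subset U$ is Borel. Each $x\in\Omega\setminus F$ with $\varphi(x)\le Lt$ has $r(x)\le100$, and also has $\sigma_x(V)\ge b$ if $B_x$ meets $Q'$.*

*Then:*

*(i) $V\cap\{\varphi\le Lt\}$ carries a source of mass at least $a_0$.*

*(ii) If $\alpha$ is a source, there is a flow from $\alpha$ as in Lemma 4 with $\nu(V)\ge c$ and $\nu(\varphi)\le Lt$. Moreover, $|V\cap\{\varphi\le Lt\}|\ge c$.*

It will be essential that $a_0$ does not depend on $a$.

*Proof.* In Steps 1 and 2, constants may depend on $a$ and $\Lambda$, but not on $\tau$. Let $Z\subset Q'$ be Borel with $|Z|\ge|Q'|/2$.

*Step 1: a barrier.* Let $F'\subset F$ be compact, with $w$ as in (14). If $F=\emptyset$, take $w=0$. Let $W=\phi(w)$, where $\phi:\mathbb R\to[0,1]$ is a fixed smooth function equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. Since $|\{w\ge1/3\}|\le9\Lambda\tau^2$,
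$$\int|\nabla W|^2\le C,\qquad\int|\nabla W|\le C\tau.\tag{17}$$

Let $\zeta=\chi W$, where $\chi\in C_c^\infty(\Omega)$ is a cutoff equal to $1$ on $\Omega_{a/2}$ with $|\nabla\chi|\le C$. Choose a smooth open set $\Omega'$ with $\operatorname{supp}\zeta\subset\Omega'$ and $\overline{\Omega'}\subset\Omega\setminus F'$. Solve $-\Delta p=\mathbf 1_Z$ in $\Omega'$ with zero boundary values, and extend $p$ by zero. Then $p$ is continuous, it is $C^1$ in $\Omega'$, and $0\le p\le C_0(n)$. We claim that, for small $\tau$,
$$\alpha(p)\ge c_0(a,\Lambda)>0.\tag{18}$$

For a point mass, this follows from Harnack's inequality, since then $\Omega'\supset\Omega_{a/2}$. For a source, test the equation with $\zeta^2/(p+\tau)$. With $v=\log\frac{C_0+1}{p+\tau}$, this gives
$$\int_Z\frac{\zeta^2}{p+\tau}+\frac12\int\zeta^2|\nabla v|^2\le2\int|\nabla\zeta|^2\le C.$$
We have $0\le v\le C+\log(1/\tau)$ and $v^2\le C/(p+\tau)$. Together with (17), these bounds yield
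$$\int_ZWv\le C,\qquad\int_{\Omega_{a/2}}|\nabla(Wv)|\le C.$$

Poincaré's inequality on the convex set $\Omega_{a/2}$ now bounds $Wv$ in $W^{1,1}$. Multiplying by a cutoff equal to $1$ on $\Omega_a$ and applying (16), we get $\alpha(Wv)\le C$. By (16) and (17), also $\alpha(1-W)\le C\tau$.

For small $\tau$, it follows that $v\le C$ on a set of $\alpha$-measure at least $a/2$. On this set $p+\tau\ge1/C$. Decreasing $\tau$ gives (18).

*Step 2: the flow covers $Q'$.* Work in $U\cap Q(0,200)$. Take a flow from $\alpha$ in
$$O=\{x\in\Omega\setminus F:\varphi(x)<L_1t\}.$$
Since $\beta(\varphi)\le\alpha(\varphi)\le Ct$, we can fix $L_1=L_1(a,\Lambda)$ in advance so that $\beta\{\varphi\ge L_1t\}\le c_0/(4C_0)$. Choose a compact $F'\subset F$ with $\beta(F\setminus F')\le c_0/(4C_0)$, and construct $p$ as in Step 1. Since $\beta(O)=0$, we have $\beta(p)\le c_0/2$.

The maximum principle in $B_x\cap\Omega'$ gives $p(x)-Pp(x)\le\int_ZG_x$. Applying (3) to $-p$, we obtain
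$$\int_Zu\ge\alpha(p)-\beta(p)\ge c_0/2.\tag{19}$$
The flow does not depend on $Z$, so (19) holds for every $Z$ as above.

*Step 3: proof of (i).* In this step constants depend only on $n$. The function $u$ vanishes outside $\bigcup_{x\in O}B_x$. By (19), these balls cover at least half of $Q'$. Vitali's lemma gives finitely many disjoint balls $B_{x_j}$, each meeting $Q'$, with $x_j\in O$ and radii satisfying $\sum r_j^n\gtrsim1$.

The measure $\alpha'=\sum r_j^n\sigma_{x_j}$ has bounded mass. We check that $\alpha'(Q(z,s))\lesssim s^{n-1}$ for $s\le1$. The balls with $r_j\le s$ contribute $\lesssim s^n$, by disjointness. Boundedly many of the others meet $Q(z,s)$, and each contributes $\lesssim r_js^{n-1}$ by (F3).

By (F2), $\sigma_{x_j}(\varphi)\lesssim L_1t$. So $\sigma_{x_j}(V\cap\{\varphi\le Lt\})\ge b/2$ if $L/L_1$ is large. Restrict $\alpha'$ to this set and multiply by a small dimensional constant. This proves (i).

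*Step 4: proof of (ii).* By (F2) and (19),
$$\nu(V)\ge b\int_{B_x\cap Q'\ne\emptyset}r^2\,dm\gtrsim\int_{Q'}u\ge c_0/2.$$
Also $\nu(\varphi)\lesssim L_1t$. For large $L$, the set $V\cap\{\varphi\le Lt\}$ therefore carries at least half of $\nu(V)$. Since $\|\nu\|_2\le C$ by Lemmas 3 and 4, its volume is bounded below. ∎

## 6. The local theorem

**Proposition 6.** *For $n\ge3$ and $0<\kappa<1/10$ there is $\eta>0$ with the following property. Let the metric be nearly flat, let $X$ be $\mathbb R^n$ or $\{x_n>0\}$, and let $U=X\cap Q(0,1000)$.*

*For $x\in X\cap Q(0,50)$, let $B_x$ be balls with Borel radii and $\overline{B_x}\subset U$, none of which contains $Q(0,1/10)$. Let $\varphi_1,\varphi_2\in C_b(U)$ be nonnegative, with $P\varphi_i=\varphi_i$ on $X\cap Q(0,50)$. Suppose that $H=\varphi_1+\varphi_2$ is harmonic and $H(e_n)=1$.*

*Then $\max(\varphi_1(x_1),\varphi_2(x_2))>\eta$ for all $x_1,x_2\in Q(0,1)$ of height at least $\kappa$.*

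*Proof.* Suppose that $\varphi_i(x_i)\le\eta$ for $i=1,2$. We will choose constants in the order $\Lambda$, $\gamma$, $a$, $\tau$, and finally $\eta$. The symbol $o(1)$ refers to $\eta\to0$ with the other constants fixed, uniformly in the data. The hypothesis on the balls gives $r(x)\le1.01(|x|+0.1)$.

*Step 1: a source for $\varphi_1$ and a measure for $\varphi_2$.* Put
$$Q_1=Q(e_n/4,1/10),\qquad V_1=Q(0,1/2)\cap\{\operatorname{ht}\ge b\},$$
$$Q_2=Q(7e_n,1/10),\qquad V_2=Q(0,30)\cap\{x_n>6\}.$$
If $B_x$ meets $Q_1$, then $\partial B_x$ meets $Q(0,0.35)$, because $B_x$ omits a point of $Q(0,1/10)$. So $\sigma_x(V_1)\ge b$ by (F5). If $|x|<10$ and $B_x$ meets $Q_2$, apply (F5) at a point of $\partial B_x$ with largest last coordinate. This gives $\sigma_x(V_2)\ge b$.

Apply Lemma 5(i) to the point mass at $x_i$, with $F=\emptyset$, $\Omega=Q(0,10)\cap\{\operatorname{ht}>\kappa/2\}$, and the pair $Q_i,V_i$. We obtain sources $\alpha_i$ of mass at least $a_0$ carried by $V_i\cap\{\varphi_i\le t_0\}$, where $t_0=C(\kappa)\eta$.

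Next apply Lemma 5(ii) to $\alpha_2$, with $F=\emptyset$, $\Omega=Q(0,40)\cap\{\operatorname{ht}>1/20\}$, and the pair $Q_1,V_1$. We obtain a $C$-admissible measure $\mu'$ such that $\nu=S\mu'$ satisfies
$$\|\nu\|_2\le C,\qquad\nu(Q(0,1/2))\ge c,\qquad\nu(\varphi_2)\le Ct_0.$$
Moreover, (12) holds for every ball contained in $Q(0,6)$.

Write $E_t=\{x\in U:\varphi_1(x)\le t\}$ and $E^*=E_{\eta^{1/4}}$. Then
$$\nu(E^*)=o(1).\tag{20}$$
Indeed, for each $h>0$ the $L^2$ bound gives $\nu\{\operatorname{ht}<h\}\lesssim\sqrt h$. On $Q(0,200)\cap\{\operatorname{ht}\ge h\}$, Harnack's inequality gives $H\ge c(h)$. For small $\eta$, we therefore have $\varphi_2\ge c(h)/2$ on the part of $E^*$ in this set. That part has $\nu$-measure $o(1)$, and (20) follows.

Let $Y$ be the set of $y\in (X\cap Q(0,1/2))\setminus E^*$ such that
$$\nu(Q(y,\rho))\ge c'\rho^n\qquad\text{for all }0<\rho\le1.\tag{21}$$
By Besicovitch's covering theorem, the points of $Q(0,1/2)$ where (21) fails have $\nu$-measure at most $Cc'$. Fix $c'$ small. For small $\eta$ we then have $\nu(Y)\gtrsim1$, and hence $|Y|\gtrsim1$.

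By Vitali's lemma there is $c_1=c_1(n)>0$ with the following property. For any choice of radii $R(y)\in(0,1]$, $y\in Y$, we can select finitely many of the balls $Q(y,R(y))$, say $Q(y_i,R_i)$, such that
$$\text{the }Q(y_i,2R_i)\text{ are disjoint and}\quad\sum R_i^n\ge c_1.\tag{22}$$

*Step 2: most balls are soft.* For $y\in Y$ and $0<R\le1$, let
$$F(y,R)=\Big\{x\in X\cap Q(y,1.1R):\ \varphi_1(x)\le\eta^{1/2},\ \ r(x)\ge\max\big(\tfrac R{10},\tfrac32|x-y|\big)\Big\}.$$
Call $Q(y,R)$ *soft* if $R^{-1}(F(y,R)-y)$ is $(\Lambda,\tau)$-soft.

**Claim.** There is $\Lambda=\Lambda(n)$ such that, for every $\tau\in(0,1)$ and all sufficiently small $\eta$, the following holds. Every finite family of non-soft balls $Q(y_i,R_i)$ with disjoint doubles has $\sum R_i^n\le c_1/2$.

To prove this, take probability measures $\mu_i$ on $F(y_i,R_i)$ as in (15), rescaled. Put $\mu=\sum R_i^n\mu_i$. Its mass is bounded, by disjointness. For $x\in\operatorname{supp}\mu_i$ and $\rho>0$,
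$$R_i^n\int_{\ell\le\rho}\ell^{2-n}d\mu_i\le\frac{CR_i^2}\Lambda+C(\tau)\rho^2,\qquad\sum_{j\ne i}R_j^n\int_{\ell\le\rho}\ell^{2-n}d\mu_j\le C\rho^2.\tag{23}$$
For the first bound, use (15) within Euclidean distance $\tau R_i$ of $x$. The remaining part is at most $C(\tau)R_i^2$, and it vanishes unless $\rho\gtrsim\tau R_i$. For the second bound, note that $x\notin Q(y_j,2R_j)$. The $j$th term is therefore at most a constant times the integral of $|x-z|^{2-n}$ over $Q(y_j,R_j)\cap Q(x,C\rho)$, and these sets are disjoint.

We have $r\ge R_i/10$ on $\operatorname{supp}\mu_i$. So (23) shows that $\mu$ is $C(\tau)$-admissible, and that the double integral in Lemma 3(c) is at most $C/\Lambda+C(\tau)\theta^2$. Choosing $\theta$ small, we get
$$S\mu=g^\flat+g^\sharp,\qquad\|g^\flat\|_3\le C(\Lambda,\tau),\qquad\|g^\sharp\|_2\le C\Lambda^{-1/2}.$$

For $x\in\operatorname{supp}\mu_i$ we have $Q(y_i,r(x)/4)\subset B_x\subset Q(0,4)$. Thus $\nu(B_x)\gtrsim r(x)^n$ by (21). Inequality (12) and Lemma 3(b) give
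$$\sum R_i^n\lesssim\langle S\mu,\nu\rangle.$$

To bound the right side, split the density as $\nu=\nu_1+\nu_2$, where $\nu_1$ is the restriction of $\nu$ to $\{\nu\le\eta^{-1/8}\}\setminus E^*$. Since $P\varphi_1=\varphi_1\le\eta^{1/2}$ on the support of $\mu$, we have $(S\mu)(\varphi_1)\lesssim\eta^{1/2}$. Hence
$$\langle S\mu,\nu_1\rangle\lesssim\eta^{-1/8}\eta^{-1/4}\eta^{1/2}=o(1).$$
By (20) and the $L^2$ bound, $\|\nu_2\|_1=o(1)$. Interpolation gives $\|\nu_2\|_{3/2}=o(1)$. Therefore
$$\langle S\mu,\nu_2\rangle\le\|g^\flat\|_3\|\nu_2\|_{3/2}+\|g^\sharp\|_2\|\nu\|_2\le o(1)+C\Lambda^{-1/2}.$$
The last constant depends only on $n$, and the claim follows. We fix this $\Lambda$.

*Step 3: growth in a soft ball.* Let $Q(y,R)$ be soft. Translate and magnify so that $y=0$ and $R=1$. For $0<a\le a_0$, say that the level $t$ is *$a$-present* in the ball if, in these coordinates, $E_t\cap Q(0,1)\cap\{\operatorname{ht}\ge2a\}$ carries a source of mass at least $a$.

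We apply Lemma 5 with $F=F(y,R)$ and
$$\Omega=Q(0,1.1)\cap\{\operatorname{ht}>a\},\qquad Q'=Q(0.4e_n,1/10),\qquad V=Q(0,1)\cap\{\operatorname{ht}\ge b\}.$$
To check its last hypothesis, let $x\in\Omega\setminus F$ with $\varphi_1(x)\le\eta^{1/2}$. Then
$$r(x)<\max(0.1,\,1.5|x|)<0.99(|x|+0.6).$$
So $B_x$ does not contain $Q(0,0.7)$. If $B_x$ meets $Q'$, then $\partial B_x$ meets $Q(0,0.7)$, and $\sigma_x(V)\ge b$ by (F5).

Suppose that $t$ is $a$-present. By Lemma 5(i), the level $L(a,\Lambda)t$ is $a_0$-present. Now apply Lemma 5(ii) at that level, with $a_0$ in place of $a$. In the original coordinates, the conclusion is as follows.

There is $\gamma=\gamma(n)>0$, *independent of $a$*, and for each $a$ there are $\tau$ and $L'>1$, such that
$$|E_{L't}\cap Q(y,R)|\ge2\gamma R^n\tag{24}$$
whenever $Q(y,R)$ is soft, $t$ is $a$-present in it, and $L't\le\eta^{1/2}$.

*Step 4: iteration.* Let $t_0\le t\le\eta^{1/2}$ and $y\in Y$. Let $R(y)$ be the least $R\in(0,1]$ with $|E_t\cap Q(y,R)|=\gamma R^n$, or $R(y)=1$ if there is no such $R$. This is well defined because $\varphi_1>t$ near $y$. In both cases,
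$$|E_t\cap Q(y,R(y))|\le\gamma R(y)^n.\tag{25}$$

The level $t$ is $a$-present in $Q(y,R(y))$ for some $a=a(n)$. In the first case, take as source a small multiple of Lebesgue measure on the magnified copy of $E_t\cap Q(y,R(y))$, after discarding the points of height less than $2a$. In the second case, take $\alpha_1$. Fix this $a$, and then fix $\tau$ and $L'$ as in Step 3.

Select balls as in (22). By the claim, the soft ones satisfy $\sum R_i^n\ge c_1/2$. By (24) and (25),
$$|(E_{L't}\setminus E_t)\cap Q(0,2)|\ge\gamma c_1/2\qquad\text{whenever }t_0\le t\le\eta^{1/2}/L'.$$
Choose an integer $N$ with $N\gamma c_1/2>|Q(0,2)|$. Since $t_0=C(\kappa)\eta$, we have $(L')^Nt_0\le\eta^{1/2}$ for small $\eta$. The levels $t=(L')^kt_0$, $0\le k<N$, then give disjoint subsets of $Q(0,2)$ whose total volume exceeds $|Q(0,2)|$. This is a contradiction. ∎

**Proof of Theorem B.** The pairs $(x,r)$ satisfying (1) and $0<r\le|x|+M$ form a $\sigma$-compact set, so we may take $r$ Borel. If $f$ is not constant, normalize it so that $\inf f=0$ and $\sup f=1$. Put $\varphi_1=1-f$ and $\varphi_2=f$.

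Let $\eta$ be given by Proposition 6 with $\kappa=1/20$, and choose $x_i$ with $\varphi_i(x_i)\le\eta$. After a dilation, $x_1,x_2\in Q(0,1)$ and $r(x)\le|x|+1/20$. Then no $B_x$ contains $Q(0,1/10)$. This contradicts Proposition 6 with $X=\mathbb R^n$. ∎

## 7. Proofs of Theorems A and C

In this section $n\ge2$, and constants may depend on $D$ and $f$. Put $\delta(x)=d(x,\partial D)$ and $\Sigma_h=\{x\in D:\delta(x)=h\}$.

At a boundary point we use boundary normal coordinates, orthonormal at that point, in which $x_n=\delta$. After sufficient magnification, uniformly over $\partial D$, the metric on $Q(0,2000)$ extends to a nearly flat metric. Thus there is $r_0>0$ such that (F2) and (F4) apply to all balls in $D$ centred in $\{\delta<r_0\}$, with $\delta$ as the height.

**Lemma 7.** *Let $f\in C_b(D)$ have the RMVP, and suppose that $f$ is not harmonic. Then there are bounded harmonic functions $H_-\le f\le H_+$ with $H=H_+-H_->0$, and constants $J\ge4$ and $c>0$, with the following property.*

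*Put $\varphi_1=H_+-f$ and $\varphi_2=f-H_-$. For each $\varepsilon\in(0,1)$ and all sufficiently small $h$, there is a Borel set $Z_h\subset\Sigma_h$ of area at least $c$ on which $H\ge c$. For every $z\in Z_h$ there are points $x_1,x_2\in D$ with*
$$d(x_i,z)\le Jh,\qquad\delta(x_i)\ge h/2,\qquad\varphi_i(x_i)<\varepsilon H(x_i).$$

*Proof. Step 1: the envelopes.* Since $f$ is bounded and continuous, it has a least superharmonic majorant $H_+$, which is bounded. Poisson modification in small balls shows that $H_+$ is harmonic on the open set $\{H_+>f\}$.

If $H_+(x)=f(x)$, choose $r$ as in (1). Then
$$H_+(x)=\omega_{x,r}(f)\le\omega_{x,r}(H_+)\le H_+(x).$$
By the minimum principle, $H_+$ equals its Poisson integral in $B(x,r)$. So $H_+$ is harmonic throughout $D$.

Likewise, the greatest subharmonic minorant $H_-$ is harmonic. As $f$ is not harmonic, $H>0$. Normalize so that $\sup H=1$. By construction, every subharmonic minorant of $\varphi_i$ is nonpositive.

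The mean $\omega_{x,r}(f)$ is continuous in $(x,r)$ on $\{0<r<\delta(x)<r_0\}$. We may therefore choose Borel radii satisfying (1) on $\{\delta<r_0\}$. There, $P\varphi_i=\varphi_i$.

*Step 2: starting measures.* Let $G$ be the Green function of $D$. Let $v_0=\min(1,C\,G1)$, with $C$ so large that $v_0=1$ on $\{\delta\ge r_0\}$. This function is superharmonic and tends to $0$ at $\partial D$. Put $\gamma=1/100$. By the maximum principle we can fix $x_0$, independent of $\varepsilon$, with $H(x_0)>1/2$ and $v_0(x_0)<\gamma$.

Let $\mathcal R$ be the reduced function of $H$ on the open set $\{\varphi_i<\gamma\varepsilon H\}$. Then $\gamma\varepsilon(H-\mathcal R)$ is a subharmonic minorant of $\varphi_i$, so $\mathcal R=H$. Let $\alpha_i$ be the balayage of the point mass at $x_0$ onto a sufficiently large compact subset of this open set. Then
$$\alpha_i(H)\ge H(x_0)-\gamma,$$
and $\alpha_i(v)\le v(x_0)$ for every nonnegative superharmonic $v$. In particular,
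$$\alpha_i(D)\le1,\qquad\alpha_i(\varphi_i)\le\gamma\varepsilon,\qquad\alpha_i(v_0)\le\gamma,\qquad G\alpha_i\le G(x_0,\cdot).$$

*Step 3: both flows cover most of $\Sigma_h$.* Take $h$ so small that $x_0$ and the supports of the $\alpha_i$ lie in $\{\delta>h\}$. Let $\psi_h$ be the continuous function that equals $H$ on $\{\delta\ge h\}$, is harmonic on $\{\delta<h\}$, and vanishes on $\partial D$. Then $\psi_h\le H$, and $\psi_h=G\lambda_h$ for a measure $\lambda_h$ on $\Sigma_h$.

The density of $\lambda_h$ is the normal derivative of $H-\psi_h$ from the side $\{\delta<h\}$. Since $0\le H-\psi_h\le H$, Harnack's inequality and the boundary gradient estimate at scale $h$ bound this density by $CH/h$.

Choose $h'\in(0,h)$ with $\psi_h\le\gamma$ on $\{\delta\le h'\}$. Take a flow $(m_i,\beta_i)$ from $\alpha_i$ in
$$O_i=\{h'<\delta<r_0,\ \varphi_i<\varepsilon H\},$$
and put $u_i=\int G_x\,dm_i$. By Lemma 1, $u_i\le G(x_0,\cdot)$. Off $O_i$ we have $\psi_h\le\gamma+v_0+\varphi_i/\varepsilon$, so $\beta_i(\psi_h)\le3\gamma$. By (2) and (3),
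$$\int u_i\,d\lambda_h=\alpha_i(\psi_h)-\beta_i(\psi_h)\ge H(x_0)-4\gamma.$$

*Step 4: large balls contribute little.* Let $B_x$ have radius $r>4h$. Each point of $B_x\cap\Sigma_h$ is within distance $h$ of $\partial B_x$. By (F2) and (F4),
$$\int G_x\,d\lambda_h\lesssim hr^{1-n}\cdot h^{-1}\cdot(hr)^{(n-1)/2}\le(h/r)^{1/2}.$$
For $\rho\ge h$, the balls with $\rho<r\le2\rho$ that meet $\Sigma_h$ lie in $\{\delta\le5\rho\}$. By (F2), their centres have $m_i$-measure at most
$$C\rho^{-2}\int_{\delta\le5\rho}G(x_0,\cdot)\le C,$$
since $G(x_0,\cdot)$ is integrable and is $O(\delta)$ near $\partial D$. Summing over dyadic $\rho$, the balls with $r>Jh$ contribute at most $CJ^{-1/2}$ to $\int u_i\,d\lambda_h$. Fix $J\ge4$, independent of $\varepsilon$ and $h$, so that this is at most $\gamma$.

Put $u_i'=\int_{r\le Jh}G_x\,dm_i$. Then
$$0\le u_i'\le G(x_0,\cdot),\qquad\int u_i'\,d\lambda_h\ge H(x_0)-5\gamma.$$
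The measure $G(x_0,\cdot)\lambda_h$ has total mass $\psi_h(x_0)=H(x_0)$. It therefore gives mass at most $5\gamma$ to $\{u_i'=0\}$, and mass at least $2/5$ to $\{u_1'>0,\ u_2'>0\}$. Its density with respect to area is at most $CH$. So, for small $c$, the set
$$Z_h=\Sigma_h\cap\{u_1'>0,\ u_2'>0,\ H\ge c\}$$
has area at least $c$.

Each $z\in Z_h$ lies in balls $B_{x_i}$ with $x_i\in O_i$ and $r(x_i)\le Jh$. Finally, $h\le\delta(x_i)+r(x_i)\le2\delta(x_i)$. ∎

**Proof of Theorem A.** Suppose that $f$ is not harmonic, and apply Lemma 7. Put $\kappa=1/(4(J+1))$, and let $\eta$ be given by Proposition 6. For small $\varepsilon$ and then small $h$, take $z\in Z_h$ and the associated points $x_1,x_2$.

Use boundary normal coordinates at the boundary point nearest to $z$, magnified so that the length $2(J+1)h$ becomes $1$. In these coordinates $D$ is $\{x_n>0\}$, and $x_1,x_2\in Q(0,1)$ have height at least $\kappa$. No ball $B_x$ contains the origin, since the origin lies on $\partial D$.

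Divide $\varphi_1$ and $\varphi_2$ by $H(e_n)$. By Harnack's inequality, the normalized functions satisfy $\varphi_i(x_i)\le C(n,\kappa)\varepsilon$. For $\varepsilon\le\eta/C(n,\kappa)$, this contradicts Proposition 6. ∎

**Proof of Theorem C.** By Fatou's theorem, bounded harmonic functions on $D$ have nontangential limits almost everywhere.

Conversely, suppose that $f$ has such limits but is not harmonic. Apply Lemma 7 with $\varepsilon=1/4$ along a sequence $h_k\to0$. The normal projections of the sets $Z_{h_k}$ to $\partial D$ have measure bounded below. So a set of positive measure lies in infinitely many of them.

Choose $\xi$ in this set at which $f$, $H_+$ and $H_-$ all have nontangential limits, and denote these limits by a star. The corresponding points $z$, $x_1$ and $x_2$ tend to $\xi$ nontangentially. Hence $H^*\ge c>0$, and $\varphi_i^*\le H^*/4$ for $i=1,2$. This contradicts $\varphi_1+\varphi_2=H$. ∎
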